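\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Span}{span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=1pt}

\title{Willmore stability and instability of the Lawson surfaces\\ via Montiel--Ros partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Willmore index and nullity of the Lawson surfaces $\xi_{m-1,k-1}\subset\Sp^3$ for a set of pairs $(m,k)$ of density one. The index equals four when $m/k$ lies in one of an explicit infinite sequence of intervals. Otherwise it vanishes, and the surface is a strict local minimizer of the Willmore energy modulo M\"obius transformations. In particular, there are embedded local minimizers of arbitrarily large energy, there are arbitrarily many of them in a single genus, and infinitely many Lawson surfaces are Willmore unstable. The proof combines a Neumann partition into Lawson discs with a twisting by complex characters of the rotation group.
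\end{abstract}

\section{Introduction}

The Willmore energy $\W(\Sigma)=\int_\Sigma(1+H^2)$ of closed surfaces in the round sphere $\Sp^3$ attains its infimum in every genus \cite{Simon,BauerKuwert}, and this infimum is less than $8\pi$ \cite{Kusner}. The minimizer in genus one is the Clifford torus \cite{MarquesNeves}. In genus $g$ it was conjectured by Kusner \cite{Kusner} to be the Lawson surface $\xi_{g,1}$, in agreement with the experiments of \cite{HKS}. Much less is understood about local minimizers other than the global ones. Since minimal surfaces are critical for $\W$, the first candidates are the remaining surfaces $\xi_{m-1,k-1}$, $m\geq k\geq3$, constructed by Lawson \cite{Lawson}, which are embedded and have genus $(m-1)(k-1)$. The problem addressed here is to decide which of them are Willmore stable.

By a formula of Weiner \cite{Weiner}, the Willmore index $\ind_\W$ of a minimal surface in $\Sp^3$ is the number of eigenvalues of its Jacobi operator in the interval $(-2,0)$. Stability is therefore a spectral gap, located above a number of eigenvalues that grows with the genus. The closest earlier work is that of Kusner and Wang \cite{KusnerWang} on the Willmore stability of minimal surfaces in spheres. They estimate the area index of the Lawson surfaces from below by counting nodal domains of linear functions of the unit normal, which are eigenfunctions with eigenvalue $-2$. Such a count yields the gap when it matches the full area index. That index was computed for $\xi_{g,1}$ by Kapouleas and Wiygul \cite{KW20}, and again by Karpukhin and Schulz \cite{KarpukhinSchulz}. The stability of $\xi_{g,1}$ belongs to this line of work and is not claimed here. To the best of our knowledge, the question had not been decided for any surface with $m\geq k\geq3$.

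The answer turns out to change infinitely often as the ratio $m/k$ grows. For each integer $a\geq2$ set
\begin{equation}\label{windows}
I_a=\Bigl\{\rho\geq1:\ \rho^2<a^2+ah\ \text{ and }\ a^2+\frac{a\rho^2}{h}<1+\rho h,\ \text{ where }h=\sqrt{1+\rho^2}\Bigr\}.
\end{equation}
These sets are non-empty open intervals $I_a=(\rho_a^-,\rho_a^+)$ with disjoint closures (Lemma~\ref{lem:windows}). Numerically,
\[
I_2\approx(2.79,\,3.30),\qquad I_3\approx(4.57,\,4.90),\qquad I_4\approx(6.27,\,6.51).
\]

\begin{theorem}[Willmore index and nullity of $\xi_{m-1,k-1}$]\label{main}
Let $X\subset[1,\infty)$ be a compact set containing none of the points $\rho_a^\pm$. There exists $k_0$ such that, for all integers $m\geq k\geq k_0$ with $m/k\in X$,
\[
\nul_\W(\xi_{m-1,k-1})=10,\qquad
\ind_\W(\xi_{m-1,k-1})=\begin{cases}4&\text{if }m/k\in\bigcup_{a\geq2}I_a,\\ 0&\text{otherwise.}\end{cases}
\]
In the second case every surface sufficiently $C^2$-close to $\xi_{m-1,k-1}$ has strictly larger Willmore energy, unless it is a M\"obius image of $\xi_{m-1,k-1}$.
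\end{theorem}

We call a surface with this last property a \emph{strict local minimizer}.

\begin{corollary}[Local minimizers of large energy]\label{cor:stable}
For all sufficiently large $k$ and all $m$ with $k\leq m\leq 11k/4$, the surface $\xi_{m-1,k-1}$ is a strict local minimizer. The energies of these surfaces tend to infinity with $k$. For every $n$ there is a genus in which $n$ of them are pairwise M\"obius inequivalent.
\end{corollary}

\begin{corollary}[Instability and density]\label{cor:unstable}
For all sufficiently large $k$, the surface $\xi_{3k-1,k-1}$ has Willmore index $4$. Among the pairs $3\leq k\leq m\leq n$, the proportion with Willmore index $4$ tends, as $n\to\infty$, to
\[
\vartheta=\sum_{a\geq2}\Bigl(\frac1{\rho_a^-}-\frac1{\rho_a^+}\Bigr)\approx0.09,
\]
and the proportion of strict local minimizers tends to $1-\vartheta$.
\end{corollary}

The theorem is asymptotic and we do not compute $k_0$. It leaves open the cases where $k$ stays bounded, where $m/k\to\infty$, and where $m/k$ approaches some $\rho_a^\pm$.

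Our method comes from Carlotto, Schulz and Wiygul \cite{CSW}. They developed the partitioning technique of Montiel and Ros \cite{MontielRos} for group actions twisted by a sign, noted that the twist may be taken in $\mathrm U(1)$, and combined the technique with regionwise spectral convergence. We cut the Lawson surface into its $2mk$ Plateau discs, which are permuted simply transitively by an abelian group. The Neumann problem on one disc has index one, so each character of the group carries at most one negative eigenvalue. This step uses positive Jacobi fields and nodal arguments in the manner of \cite{KW20} and \cite{ChoeSoret}.

It then remains to compare one eigenvalue per character with $-2$ and $0$. For large $m$ and $k$, the surface consists of two families of almost totally geodesic caps, joined along a thin seam near a flat torus. We do not need to identify the limit shape of the seam. The Neumann form has a single negative direction and hence obeys a reverse Cauchy--Schwarz inequality. Applied to one explicit Jacobi field, this gives the exact leading contribution of the seam. A related transition in the twisting parameter was found by Wiygul \cite{Wiygul} for the area index of Karcher's six-ended saddle tower.

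\section{Notation and standing assumptions}

\subsection{The Jacobi and Willmore forms}

Let $\Sigma\subset\Sp^3$ be a closed embedded minimal surface, with unit normal $\nu$, second fundamental form $A$ and Jacobi operator $L=\Delta+|A|^2+2$. We call $\lambda$ an \emph{eigenvalue} if $Lu=-\lambda u$ for some $u\neq0$. Under a normal variation $u\nu$, the mean curvature has derivative $\pm\frac12Lu$ and the area has second derivative $-\int uLu$. This gives Weiner's formula
\begin{equation}\label{weiner}
\W''(u)=\frac12\int_\Sigma Lu\,(Lu-2u).
\end{equation}
On an eigenfunction it equals $\frac12\lambda(\lambda+2)\|u\|_{L^2}^2$. Hence $\ind_\W(\Sigma)$ counts the eigenvalues in $(-2,0)$, and $\nul_\W(\Sigma)$ is the sum of the multiplicities of $-2$ and $0$. Normal components of Killing fields have eigenvalue $0$. The Cartesian components $\nu^1,\dots,\nu^4$ of $\nu$ are the normal components of conformal gradient fields, and they have eigenvalue $-2$. From now on, functions are allowed to be complex-valued.

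\subsection{The Lawson surfaces}

Write the points of $\Sp^3\subset\C^2$ as
\[
(z,w)=(x_1+\ii x_2,\,x_3+\ii x_4)=(\cos t\,e^{\ii\theta},\,\sin t\,e^{\ii\varphi}),\qquad 0\leq t\leq\pi/2 .
\]
Let $e_t,e_\theta,e_\varphi$ be the associated orthonormal frame and $\nu_t,\nu_\theta,\nu_\varphi$ the components of $\nu$ in it. We also write $\nu=(\nu_z,\nu_w)\in\C^2$. Given $m\geq k\geq3$, set
\[
\alpha=\frac{\pi}{2m},\qquad\beta=\frac{\pi}{2k},\qquad\Omega=\{|\theta|\leq\alpha,\ |\varphi|\leq\beta\}.
\]
Let $\Gamma$ be the geodesic quadrilateral formed by the edges $\{\theta=\pm\alpha,\ \varphi=\pm\beta\}$ of the tetrahedron $\Omega$. Let $G$ be the abelian group of order $2mk$ formed by the rotations
\[
\mathsf R_{p,q}(z,w)=(e^{2\ii p\alpha}z,\,e^{2\ii q\beta}w),\qquad p+q\text{ even}.
\]
We quote the following facts from \cite{Lawson} and \cite[Section 3]{KW22}.

\begin{proposition}[The Lawson disc]\label{prop:lawson}
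There is an embedded minimal disc $D\subset\Omega$ with $D\cap\partial\Omega=\partial D=\Gamma$, of least area among the discs in $\Omega$ spanning $\Gamma$, with the following properties.
\begin{enumerate}
\item The images of $D$ under $G$ have disjoint interiors. Their union is the smooth embedded surface $\Sigma=\xi_{m-1,k-1}$, which is invariant under the half-turns about the edges of $\Gamma$.
\item $D$ and $\Sigma$ are invariant under the reflections $x_2\mapsto-x_2$ and $x_4\mapsto-x_4$. The two mirrors cut $D$ into four congruent curvilinear triangles.
\item The umbilics of $\Sigma$ are the $2m+2k$ vertices of these discs.
\item The Killing field $x_1\partial_{x_3}-x_3\partial_{x_1}$ is nowhere tangent to the interior of $D$.
\end{enumerate}
\end{proposition}

The triangle $T=D\cap\{x_2\geq0,\,x_4\geq0\}$ has vertices $P_1=(e^{\ii\alpha},0)$, $P_2=(0,e^{\ii\beta})$ and a point $O$ lying on both mirrors. Its sides are the edge $\ell=\{\theta=\alpha,\varphi=\beta\}$, which we parametrize by $t$, and the arcs
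\[
\mu_1=T\cap\{x_2=0\}\ \text{ from $O$ to $P_2$},\qquad \mu_2=T\cap\{x_4=0\}\ \text{ from $O$ to $P_1$}.
\]
Because $D\subset\Omega$, the outward conormal $\eta$ and a choice of $\nu$ are given along $\ell$ by
\[
\eta=\cos\gamma\,e_\theta+\sin\gamma\,e_\varphi,\qquad\nu=\sin\gamma\,e_\theta-\cos\gamma\,e_\varphi,
\]
where $\gamma=\gamma(t)\in[0,\pi/2]$, $\gamma(0)=\pi/2$ and $\gamma(\pi/2)=0$. Both reflections preserve $\nu$, as one sees at $P_1$ and $P_2$, while the half-turns reverse it. Hence $\mathsf R_{p,q}$ multiplies $\nu$ by $(-1)^p$.

Along $\ell$ we have $\partial_t\nu=\gamma'\eta$. Since $A$ is symmetric and trace-free, it follows that $\partial_\eta\nu=\gamma'e_t$ and $|A|^2=2(\gamma')^2$. By Proposition~\ref{prop:lawson}(iii) we conclude that $\gamma'<0$ on $(0,\pi/2)$.

We shall use three Jacobi fields:
\begin{gather}
J_1=\langle\partial_\theta,\nu\rangle=\nu_\theta\cos t,\qquad J_2=-\langle\partial_\varphi,\nu\rangle=-\nu_\varphi\sin t,\notag\\
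K=x_1\nu^3-x_3\nu^1=\nu_t\cos\theta\cos\varphi+\nu_\theta\sin t\sin\theta\cos\varphi-\nu_\varphi\cos t\cos\theta\sin\varphi.\label{K}
\end{gather}
The fields $J_1,J_2$ are even under the half-turns, so $\partial_\eta J_1=\partial_\eta J_2=0$ on $\Gamma$. On $\ell$ one computes
\begin{equation}\label{edge}
\begin{gathered}
J_1=\cos t\sin\gamma,\qquad J_2=\sin t\cos\gamma,\\
K=\sin\alpha\cos\beta\,\sin t\sin\gamma+\cos\alpha\sin\beta\,\cos t\cos\gamma,\\
\partial_\eta K=(\eta^1\nu^3-\eta^3\nu^1)+\gamma'(x_1e_t^3-x_3e_t^1)=-\sin\alpha\sin\beta+\gamma'\cos\alpha\cos\beta .
\end{gathered}
\end{equation}
Thus $d\omega=-\partial_\eta K\,dt$ is a positive measure on $\ell$. By Proposition~\ref{prop:lawson}(iv), $K>0$ in the interior of $D$.

\subsection{Group actions}

On $H^1(D)$, with no boundary condition, consider the Hermitian forms
\[
Q_\lambda(u,v)=\frac14\int_D\Bigl(\nabla u\cdot\nabla\bar v-(|A|^2+2+\lambda)u\bar v\Bigr),\qquad Q=Q_0,\qquad Q_\lambda(u)=Q_\lambda(u,u).
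\]
Each $u$ splits as $u_0+u_1+u_2+u_3$. Here $u_0$ is even under both reflections, $u_1$ is odd in $x_2$ only, $u_2$ is odd in $x_4$ only, and $u_3$ is odd in both. We refer to these as types $0,1,2,3$. The types are mutually $Q_\lambda$-orthogonal, and on each of them $Q_\lambda$ is the corresponding integral over $T$. The fields $K,J_1,J_2$ have types $0,1,2$ respectively. Green's formula gives
\begin{equation}\label{green}
Q(u,K)=-\int_\ell u_0\,d\omega,\qquad\text{and in particular}\qquad Q(K)<0.
\end{equation}

For integers $a,b$ we define
\[
V_{a,b}=\bigl\{u\in H^1(\Sigma):\ u\circ\mathsf R_{p,q}=(-1)^pe^{2\ii(pa\alpha+qb\beta)}u\ \text{ for all }\mathsf R_{p,q}\in G\bigr\}.
\]
The space $V_{a,b}$ depends only on $(a,b)$ modulo the lattice generated by $(m,\pm k)$. The $2mk$ distinct spaces decompose $H^1(\Sigma)$ and the spectrum of $L$. The reflections show that the spaces $V_{\pm a,\pm b}$ are isospectral. It therefore suffices to consider
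\begin{equation}\label{range}
a,b\geq0,\qquad a\alpha+b\beta\leq\pi/2.
\end{equation}

We identify $u\in V_{a,b}$ with its restriction to $D$. The form $\int_\Sigma(|\nabla u|^2-(|A|^2+2+\lambda)|u|^2)$ then equals $8mk\,Q_\lambda(u)$, and $H^1_0(D)\subset V_{a,b}$. The rotations $\mathsf R_{1,1}$ and $\mathsf R_{1,-1}$ pair opposite edges of $\Gamma$. With $\psi_\pm=a\alpha\pm b\beta$, every $u\in V_{a,b}$ therefore satisfies, on $\ell$,
\begin{equation}\label{matching}
(u_0+u_3)\cos\psi_+=\ii(u_1+u_2)\sin\psi_+,\qquad(u_0-u_3)\cos\psi_-=\ii(u_1-u_2)\sin\psi_-.
\end{equation}

\section{Fundamental tools}

The results of this section hold for all $m\geq k\geq3$.

\subsection{Positive Jacobi fields}

For a real Jacobi field $Y$ and a Lipschitz function $f$, integration by parts gives
\begin{equation}\label{picone}
4Q(fY)=\int_DY^2|\nabla f|^2+\int_\Gamma|f|^2\,Y\partial_\eta Y.
\end{equation}
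Let $\Pi_1$ be the union of the $2k$ images of $D\cap\{x_2>0\}$ under the group generated by the half-turns about the edges through $P_1$. This is an open subset of $\Sigma$ contained in $\{0<\theta<2\alpha\}$, and its boundary consists of copies of $\mu_1$. Define $\Pi_2$ around $P_2$ in the same way.

\begin{lemma}[Positivity]\label{lem:pos}
\begin{enumerate}
\item $Q$ is positive definite on $H^1_0(D)$.
\item For $j=1,2$ we have $J_j>0$ on $\Pi_j$. In particular, $\Pi_j$ is stable.
\item Set $J=J_1+J_2$. For every $u\in H^1(D)$ and $j=1,2$,
\[
Q(u_j)\geq\int_TJ_j^2\,|\nabla(u_j/J_j)|^2,\qquad Q(u_3)\geq\int_TJ^2\,|\nabla(u_3/J)|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{picone}, density and lower semicontinuity, $4Q(u)\geq\int_DK^2|\nabla(u/K)|^2$ for $u\in H^1_0(D)$. Since $K\notin H^1_0(D)$, this proves (i).

By \eqref{edge}, $J_1\geq0$ on the boundary of the half disc $D\cap\{x_2>0\}$. Its negative part there, extended by zero, is an element of $H^1_0(D)$ on which $Q$ vanishes. So it is zero by (i), and $J_1\geq0$ on $\Pi_1$. As $J_1(P_1)=1$, the strong maximum principle gives (ii) for $J_1$. The case of $J_2$ is the same.

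For (iii), approximate $u_j$ on $T$ by Lipschitz functions vanishing near $\mu_j$, and $u_3$ by Lipschitz functions vanishing near $\mu_1\cup\mu_2$. Identity \eqref{picone} applies on $T$ with $Y=J_j$ or $Y=J$, and it has no boundary term. Then pass to the limit.
\end{proof}

\subsection{The Neumann problem on a Lawson disc}

\begin{lemma}[Neumann index and nullity]\label{lem:neumann}
The form $Q$ on $H^1(D)$ has index one and kernel $\Span(J_1,J_2)$. Consequently, if $Q(v)<0$, then every $u\in H^1(D)$ satisfies
\begin{equation}\label{reverse}
Q(u)\geq\frac{|Q(u,v)|^2}{Q(v)},
\end{equation}
and $Q(u)=Q(u,v)=0$ implies $u\in\Span(J_1,J_2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pos}(iii), $Q$ is non-negative on types $1,2,3$ and vanishes there only on $\Span(J_1,J_2)$. Since $Q(K)<0$, it remains to show that the second Neumann eigenvalue on $T$ is positive.

Suppose that it is not, and let $f$ be a real second eigenfunction. It changes sign, and it is smooth up to the boundary by reflection. Let $U$ be a component of $\{f\neq0\}$ in the closed triangle. Then $f1_U$ has non-positive energy and vanishes on an open subset of $T$. If $U$ missed $\ell$, the type $0$ extension of $f1_U$ would contradict Lemma~\ref{lem:pos}(i). If $U$ missed $\mu_j$, the type $j$ extension would be a non-zero multiple of $J_j$, which is impossible.

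So $U$ meets the relative interior of each side of $T$, and it contains a tripod joining the three sides. Each component of the complement of this tripod meets only two sides. A second nodal domain would also have to meet all three sides, which is a contradiction.

Finally, let $Q(v)<0$. Since the index is one, $Q$ is non-negative on the $Q$-orthogonal complement of $v$, which is \eqref{reverse}. A null vector in that complement is $Q$-orthogonal to the whole complement and to $v$, so it lies in the kernel.
\end{proof}

\subsection{A twisted Montiel--Ros bound}

\begin{proposition}[At most one negative eigenvalue per character]\label{prop:MR}
\begin{enumerate}
\item $V_{0,0}$ has no negative eigenvalue, and its Jacobi fields form $\Span(J_1,J_2)$.
\item Each $V_{a,b}$ has at most one negative eigenvalue, counted with multiplicity. If it has one, then it contains no non-zero Jacobi field.
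\item The negative eigenvalue of $V_{1,0}$ and of $V_{0,1}$ is $-2$.
\item $V_{1,1}$ has no negative eigenvalue, and its Jacobi fields are the multiples of $z\nu_w-w\nu_z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $J_1,J_2\in V_{0,0}$. For $u\in V_{0,0}$, \eqref{matching} gives $u_0\in H^1_0(D)$. So (i) follows from Lemma~\ref{lem:pos}.

The first claim of (ii) follows from Lemma~\ref{lem:neumann}, since $V_{a,b}\subset H^1(D)$. Suppose that $v\in V_{a,b}$ has $Q(v)<0$ and that $u\in V_{a,b}$ is a Jacobi field. Then $Q(u)=Q(u,v)=0$, so $u\in\Span(J_1,J_2)$ on $D$. By unique continuation the same holds on $\Sigma$, so $u\in V_{0,0}$. By (i) we have $V_{a,b}\neq V_{0,0}$, hence $u=0$.

Item (iii) holds because $\nu_z\in V_{1,0}$ and $\nu_w\in V_{0,1}$.

The Jacobi field $z\nu_w-w\nu_z$ belongs to $V_{1,1}$, and it is non-zero since its type $0$ part is $K$. By (ii), $V_{1,1}$ has no negative eigenvalue. If $V_{1,1}$ contained two independent Jacobi fields, some non-zero combination of them would be $Q$-orthogonal to $K$. By Lemma~\ref{lem:neumann} that combination would lie in $V_{0,0}$, which is impossible.
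\end{proof}

\section{Lawson surfaces with two large parameters}

From now on we consider a sequence of pairs $m\geq k$ with $k\to\infty$ and $m/k\to\rho\in[1,\infty)$. All limits, and the symbols $o(\cdot)$ and $O(\cdot)$, refer to this sequence. We set
\[
\eps=\sqrt{\alpha^2+\beta^2},\qquad\tau=\operatorname{arccot}\rho,\qquad\sigma=\sin\tau,\qquad\kappa=\cos\tau,
\]
so that $\alpha/\eps\to\sigma$ and $\beta/\eps\to\kappa$. Constants $c,C>0$ may depend on $\rho$ but not on $k$.

The arguments of this section use only that $0<\tau<\pi/2$. So each statement has a counterpart, obtained by exchanging $(z,\theta,\alpha,J_1)$ with $(w,\varphi,\beta,J_2)$ and $t$ with $\pi/2-t$.

\subsection{Regionwise geometric convergence}

For small $\delta>0$, we divide $T$ into the \emph{wings} $T_1(\delta)=T\cap\{t\leq\tau-\delta\}$ and $T_2(\delta)=T\cap\{t\geq\tau+\delta\}$, and the \emph{seam} between them.

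\begin{lemma}[Wings and seam]\label{lem:wings}
\begin{enumerate}
\item We have $0\leq|T|-(\alpha+\beta-\eps)\leq\alpha\beta/2$ and $\int_T|A|^2\leq C$.
\item On $T_1(\delta)$ we have $|A|\leq C_\delta\eps$ and $\nu_\theta\to1$ uniformly. The coordinates $(t,\varphi)$ map $T_1(\delta)$ diffeomorphically onto the sector $\{t\leq\tau-\delta,\ 0\leq\varphi\leq\beta\}$. In these coordinates the metric is within a factor $1+o(1)$ of $dt^2+\sin^2t\,d\varphi^2$. The counterpart holds on $T_2(\delta)$, with $\nu_\varphi\to-1$.
\item For large $k$ the seam has area at most $C\delta\eps$, with $C$ independent of $\delta$.
\item The measure $\omega$ has bounded mass, and its density on the wings is at most $C_\delta\eps$. For every continuous $F$ on $[0,\pi/2]$, both $\int F\sin\gamma\,d\omega$ and $\int F\cos\gamma\,d\omega$ tend to $F(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pos}(ii), $|\nabla t|^2=\nu_\theta^2+\nu_\varphi^2$ is positive on $T$ away from the vertices. Along $\mu_1$ and $\mu_2$, the gradient $\nabla t$ is tangent to the side by symmetry. So $t$ increases strictly from $0$ to $t_O=t(O)$ along $\mu_2$, and from $t_O$ to $\pi/2$ along $\mu_1$.

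It follows that each level set $T\cap\{t=r\}$ with $0<r<t_O$ is a single arc from $\mu_2$ to $\ell$. Along this arc $\varphi$ is strictly monotone, because $\nu_\theta>0$. Thus $T\cap\{t<t_O\}$ projects diffeomorphically onto a sector of area $\beta(1-\cos t_O)$, with Jacobian $\nu_\theta\leq1$. The counterpart holds for $t>t_O$. Writing $(\alpha,\beta)=\eps(\sin\tau',\cos\tau')$, we obtain
\[
|T|\geq\beta(1-\cos t_O)+\alpha(1-\sin t_O)=\alpha+\beta-\eps\cos(t_O-\tau').
\]
On the other hand, $\Gamma$ bounds the disc formed by the rectangle $\Omega\cap\{t=\tau'\}$, the two sectors $\Omega\cap\{\theta=\pm\alpha,\,t\leq\tau'\}$ and the two sectors $\Omega\cap\{\varphi=\pm\beta,\,t\geq\tau'\}$. Comparing areas gives $|T|\leq\alpha+\beta-\eps+\alpha\beta/2$.

These two inequalities prove the area bounds in (i), and they show that $t_O\to\tau$. By Gauss--Bonnet, $\int_\Sigma|A|^2=2|\Sigma|+8\pi\bigl((m-1)(k-1)-1\bigr)$. Dividing by $8mk$ completes the proof of (i).

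We have $t\geq t_O$ on $\partial\Pi_1$. So, for large $k$, the intrinsic ball of radius $\delta/2$ about any point of $T_1(\delta)$ lies in the stable domain $\Pi_1$. Schoen's estimate \cite{Schoen} states that $|A|\leq C/r$ at the centre of a stable intrinsic ball of radius $r\leq1$. It gives uniformly bounded geometry on smaller balls.

Let $e=(\ii e^{\ii\alpha},0)$ and $\chi=\langle x,e\rangle=\cos t\sin(\theta-\alpha)$. Then $\Delta\chi=-2\chi$, and $|\chi|\leq\alpha$ on $\Pi_1$. Interior estimates give $|\nabla\chi|+|\nabla^2\chi|\leq C_\delta\eps$ on $T_1(\delta)$. Moreover
\[
\langle e,\nu\rangle^2=1-\chi^2-|\nabla\chi|^2,\qquad\nabla^2\chi+\chi\,g_\Sigma=\pm\langle e,\nu\rangle A,\qquad e=e_\theta+O(\eps).
\]
Together with $\nu_\theta>0$, this proves (ii).

Subtracting the areas of the two sectors from the upper bound in (i) gives (iii). For (iv), recall that $|\gamma'|=|A|/\sqrt2$. By (ii), the probability measures $-\gamma'\sin\gamma\,dt$ and $-\gamma'\cos\gamma\,dt$ concentrate at $\tau$. The claims now follow from \eqref{edge}.
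\end{proof}

By \eqref{edge}, \eqref{green} and Lemma~\ref{lem:wings}(iv),
\begin{equation}\label{QK}
Q(K)=-(\alpha\sigma+\beta\kappa)+o(\eps)=-\eps+o(\eps).
\end{equation}

\subsection{Traces along an edge}

Put $d(t)=\eps\sin t\cos t$. The point $\ell(t)$ has distance at least $c\,d(t)$ from the great spheres that contain $\partial\Pi_1$ and $\partial\Pi_2$. So the intrinsic ball of that radius lies in $\Pi_1\cap\Pi_2$. On the ball of half that radius, Schoen's estimate gives $|A|\leq C/d(t)$. By Harnack's inequality, $J_1$ and $J_2$ are there comparable to their values at $\ell(t)$.

Hence, for a fixed small $c_1>0$, the Fermi coordinates
\[
\Psi(t,y)=\exp_{\ell(t)}\bigl(-c_1y\,d(t)\,\eta\bigr),\qquad 0<t<\pi/2,\quad 0\leq y\leq1,
\]
parametrize an embedded collar of $\ell$ in $T$. Its metric is uniformly equivalent to $dt^2+d(t)^2dy^2$. For a function $f$ on $T$, we call $\int_0^1f(\Psi(t,y))\,dy$ its \emph{collar average}. The next lemma shows that nothing is lost across the seam.

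\begin{lemma}[Limits of traces]\label{lem:trace}
For each $k$ let $u=fJ_1$ be a smooth function of type $1$, and let $\bar f$ be the collar average of $f$. Assume that
\[
\int_TJ_1^2|\nabla f|^2\leq\eps\qquad\text{and}\qquad|\bar f(\tau/2)|\leq1 .
\]
Then, along a subsequence, $\bar f$ converges locally uniformly on $(0,\tau)$ to a function $F$ that extends continuously to $\tau$. Moreover:
\begin{enumerate}
\item $\int_\ell u\,d\omega\to\kappa F(\tau)$;
\item $u|_\ell\to F\cos t$ in $L^2_\loc(0,\tau)$, and $u|_\ell\to0$ in $L^2_\loc(\tau,\pi/2)$;
\item for every $\lambda\leq0$,
\[
\liminf\frac1\eps\int_TJ_1^2\bigl(|\nabla f|^2-\lambda|f|^2\bigr)\geq\kappa\int_0^\tau\bigl(|F'|^2-\lambda|F|^2\bigr)\cos^2t\sin t\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y(t)=\cos t\sin\gamma(t)$ be the value of $J_1$ on $\ell$. The $t$- and $y$-derivatives in the energy on the collar give, respectively,
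\begin{equation}\label{collar}
\int_0^{\pi/2}Y^2|\bar f'|^2\sin t\cos t\,dt\leq C,\qquad\int_0^{\pi/2}\frac{Y^2\,\bigl|f|_\ell-\bar f\bigr|^2}{\sin t\cos t}\,dt\leq C\eps^2 .
\end{equation}
Since $Y\to\cos t$ locally uniformly on $[0,\tau)$, these bounds yield the limit $F$, with $F'\in L^2(\tau/2,\tau)$. They also yield the first half of (ii).

\emph{Proof of \textup{(i)}.} Fix $t_1\in[\tau/2,\tau)$. For $t\geq r$ we have $Y(t)/Y(r)\leq\cos t/\cos r$, because $\gamma$ decreases. So for $t\geq t_1$ the Cauchy--Schwarz inequality and \eqref{collar} give
\[
Y(t)^2|\bar f(t)-\bar f(t_1)|^2\leq C\cos^2t\int_{t_1}^t\frac{dr}{\cos^3r}\leq C(t-t_1).
\]
For $t\leq t_1$ and large $k$ we have $Y\geq\kappa/2$, and the same quantity is at most $C\log(t_1/t)$. Therefore, on all of $\ell$,
\begin{equation}\label{pointwise}
|u-Y\bar f(t_1)|\leq Y\bigl|f|_\ell-\bar f\bigr|+C\sqrt{|\log(t/t_1)|},
\end{equation}
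with $C$ independent of $t_1$.

We integrate \eqref{pointwise} against $\omega$. The density of $\omega$ is at most $C/d(t)$ and its mass is bounded, so $\int(d\omega/dt)^2\sin t\cos t\,dt\leq C/\eps$. By \eqref{collar}, the first term on the right contributes $O(\sqrt\eps)$. Using Lemma~\ref{lem:wings}(iv) for the other terms, we find
\[
\limsup\Bigl|\int_\ell u\,d\omega-\kappa F(t_1)\Bigr|\leq C\sqrt{\log(\tau/t_1)}.
\]
Letting $t_1\to\tau$ proves (i).

\emph{Second half of \textup{(ii)}.} Fix a compact interval $I\subset(\tau,\pi/2)$. By \eqref{collar} and \eqref{pointwise}, $\int_I|u|_\ell|^2\,dt\leq C$. On $T\cap\{t\in I\}$ use the coordinates $t$ and $y=\theta/\alpha\in[0,1]$. After rescaling by $1/\eps$, the surface has uniformly bounded geometry near this set. The solution $J_1$ is positive for $0<y<2$ and vanishes for $y=0$. So the interior and boundary Harnack inequalities show that $J_1$ is comparable to $yY(t)$ for $0\leq y\leq1$.

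Hardy's inequality $\int_0^1|f(y)-f(1)|^2dy\leq4\int_0^1y^2|\partial_yf|^2dy$ now gives
\[
\int_{T\cap\{t\in I\}}|u|^2\leq C\eps\int_I|u|_\ell|^2\,dt+C\eps^2\int_TJ_1^2|\nabla f|^2\leq C\eps .
\]
Let $\zeta(t)$ be a cutoff function supported in $I$. By \eqref{picone} and Lemma~\ref{lem:wings}(ii),
\[
\int_T|\nabla(\zeta u)|^2=\int_TJ_1^2|\nabla(\zeta f)|^2+\int_T(|A|^2+2)\zeta^2|u|^2\leq C\eps .
\]
Since $u=0$ for $y=0$, integrating across the wing gives $\int_\ell\zeta^2|u|^2\,dt\leq C\eps\int_T|\nabla(\zeta u)|^2\leq C\eps^2$.

\emph{Proof of \textup{(iii)}.} Over a compact subinterval of $(0,\tau)$, use the coordinates $t$ and $y=\varphi/\beta$. By Lemma~\ref{lem:wings}(ii), $\iint(|\partial_tf|^2+\eps^{-2}|\partial_yf|^2)\,dt\,dy$ is bounded. The trace of $f$ on $y=1$ converges to $F$, so $f$ converges weakly in $H^1$ to $F(t)$. The claim follows by lower semicontinuity and exhaustion of $(0,\tau)$.
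\end{proof}

\section{Locating the low eigenvalues}

\subsection{The limit model}

Let $a,b\geq0$ and $\lambda\in\{-2,0\}$. When $\lambda=0$ we require $a,b\geq1$. The two wings contribute the energies
\begin{align*}
\E_1(F)&=\kappa\int_0^\tau\Bigl(|F'|^2+\Bigl(\frac{b^2}{\sin^2t}-\lambda\Bigr)|F|^2\Bigr)\cos^2t\sin t\,dt,\\
\E_2(F)&=\sigma\int_\tau^{\pi/2}\Bigl(|F'|^2+\Bigl(\frac{a^2}{\cos^2t}-\lambda\Bigr)|F|^2\Bigr)\sin^2t\cos t\,dt .
\end{align*}
Define
\[
(N_1,N_2)=\begin{cases}(\kappa b+\sigma^2,\ \ \sigma a+\kappa^2)&\text{if }\lambda=-2,\\[1ex]
\Bigl(\dfrac{b(1+\kappa b)}{b+\kappa},\ \ \dfrac{a(1+\sigma a)}{a+\sigma}\Bigr)&\text{if }\lambda=0,\end{cases}
\qquad M_\lambda(a,b)=\frac{\sigma^2a^2}{N_1}+\frac{\kappa^2b^2}{N_2}.
\]

\begin{lemma}[Wing energies]\label{lem:model}
We have $\E_1(F)\geq\kappa^2N_1|F(\tau)|^2$ and $\E_2(F)\geq\sigma^2N_2|F(\tau)|^2$. Both constants are sharp among real $F\in C^\infty_c(0,\pi/2)$. Moreover $M_\lambda(a,b)$ is the maximum, over $(B_1,B_2)\neq0$, of
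\[
\frac{\sigma^2\kappa^2\,|aB_1+bB_2|^2}{\kappa^2N_1|B_1|^2+\sigma^2N_2|B_2|^2}.
\]
\end{lemma}

\begin{proof}
The Euler--Lagrange equation of $\E_1$ has a positive solution $F_*$ of finite energy, namely
\[
F_*=\frac{\tan^b(t/2)}{\cos t}\quad(\lambda=-2),\qquad F_*=\frac{(b+\cos t)\tan^b(t/2)}{\cos t}\quad(\lambda=0).
\]
Functions vanishing near $t=0$ are dense among those of finite energy; for $b=0$ one uses a logarithmic cutoff. Hence the infimum of $\E_1$ subject to $F(\tau)=1$ is $\kappa^3\sigma F_*'(\tau)/F_*(\tau)=\kappa^2N_1$. The case of $\E_2$ is symmetric, and the last assertion is the Cauchy--Schwarz inequality.
\end{proof}

Note that $M_{-2}(1,0)=M_{-2}(0,1)=M_0(1,1)=1$, in agreement with Proposition~\ref{prop:MR}.

\subsection{Eigenvalue upper bounds}

\begin{proposition}[Test functions]\label{prop:upper}
\begin{enumerate}
\item If $(a,b)$ is fixed and $M_\lambda(a,b)>1$, then for large $k$ the space $V_{a,b}$ has an eigenvalue less than $\lambda$.
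\item There is $n_0$ such that, for large $k$, every $V_{a,b}$ satisfying \eqref{range} and $a+b\geq n_0$ has an eigenvalue less than $-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\|u\|_*^2=\int_D(|\nabla u|^2+(|A|^2+2)|u|^2)$, so that $|Q(u,v)|\leq\|u\|_*\|v\|_*$. We use two test functions.

\emph{The first test function.} The Lipschitz function
\[
K^\partial=\sin\alpha\cos\beta\,|w|\,|\nu_z|+\cos\alpha\sin\beta\,|z|\,|\nu_w|
\]
has type $0$ and agrees with $K$ on $\Gamma$, by \eqref{edge}. It satisfies $\|K^\partial\|_*\leq C\eps$, by Lemma~\ref{lem:wings}(i). Thus $K^0=K-K^\partial$ lies in $H^1_0(D)\subset V_{a,b}$. By \eqref{green} we have $Q(K^\partial,K)=Q(K)$. By \eqref{K} and Lemma~\ref{lem:wings} we have $\int_D|K^0|^2=o(\eps)$. So \eqref{QK} gives
\begin{equation}\label{K0}
Q_\lambda(K^0)=-Q(K)+o(\eps)=\eps+o(\eps).
\end{equation}

\emph{The second test function.} Given real $F_1,F_2\in C_c^\infty(0,\pi/2)$, set
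\[
v=e^{\ii(a\theta+b\varphi)}\bigl(F_1(t)J_1+F_2(t)J_2\bigr)\in V_{a,b}.
\]
Its type $0$ part is $v_0=\ii\sin(a\theta)\cos(b\varphi)F_1J_1+\ii\cos(a\theta)\sin(b\varphi)F_2J_2$. We have $|J_j|\leq1$ and $|\nabla J_j|\leq C(1+|A|)$. Hence
\[
\|v_0\|_*\leq C_F(a+b)\sqrt\eps,\qquad\|v_0\|_{L^2}\leq C_F(a+b)\eps^{3/2}.
\]
Now \eqref{green} and Lemma~\ref{lem:wings}(iv) give, uniformly in $(a,b)$,
\begin{equation}\label{coupling}
\begin{aligned}
\ii\,Q_\lambda(v,K^0)={}&\sin(a\alpha)\cos(b\beta)\bigl(\kappa F_1(\tau)+o(1)\bigr)\\
&+\cos(a\alpha)\sin(b\beta)\bigl(\sigma F_2(\tau)+o(1)\bigr)+O\bigl((a+b)\eps^{3/2}\bigr).
\end{aligned}
\end{equation}
By \eqref{picone}, the $j$-th summand of $v$ has energy
\begin{equation}\label{diagonal}
\frac14\int_DJ_j^2\Bigl(|\nabla F_j|^2+F_j^2\,|a\nabla\theta+b\nabla\varphi|^2-\lambda F_j^2\Bigr).
\end{equation}
In the $Q_\lambda$-product of the two summands, all terms vanish by parity except
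\[
\frac{ab}2\int_D(\nabla\theta\cdot\nabla\varphi)\,F_1F_2J_1J_2 .
\]

\emph{Proof of \textup{(i)}.} For fixed $(a,b)$ this last term is $o(\eps)$, since $J_1J_2\to0$ on both wings. Lemma~\ref{lem:wings} then gives
\[
Q_\lambda(v)=\eps\bigl(\E_1(F_1)+\E_2(F_2)\bigr)+o(\eps),\qquad|Q_\lambda(v,K^0)|=\eps\sigma\kappa\,|aF_1(\tau)+bF_2(\tau)|+o(\eps).
\]
If $M_\lambda(a,b)>1$, then by Lemma~\ref{lem:model} and \eqref{K0} we can choose $F_1,F_2$ so that, for large $k$,
\begin{equation}\label{det}
Q_\lambda(v)\,Q_\lambda(K^0)<|Q_\lambda(v,K^0)|^2 .
\end{equation}
Hence $Q_\lambda$ takes a negative value on $\Span(v,K^0)\subset V_{a,b}$.

\emph{Proof of \textup{(ii)}.} Suppose that $a\alpha\geq b\beta$; the other case is symmetric. Then $b\leq Ca$, and \eqref{range} gives $\sin(a\alpha)\cos(b\beta)\geq ca\eps$. Take $F_2=0$. Take $F_1$ supported in $\{|t-\tau|<\delta\}$, with $F_1(\tau)=1$, $|F_1|\leq1$ and $|F_1'|\leq2/\delta$.

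By \eqref{K0}, \eqref{coupling}, \eqref{diagonal} and Lemma~\ref{lem:wings}(iii),
\[
0<Q_{-2}(K^0)\leq2\eps,\qquad|Q_{-2}(v,K^0)|\geq ca\eps,\qquad Q_{-2}(v)\leq C\eps\,(\delta^{-1}+\delta a^2).
\]
These hold for all $k$ beyond a threshold that depends on $\delta$ but not on $(a,b)$, and $c,C$ are independent of $\delta$. Choosing first $\delta$ small and then $n_0$ large, we obtain \eqref{det} with $\lambda=-2$.
\end{proof}

\subsection{Eigenvalue lower bounds}

\begin{proposition}[Positivity below the threshold]\label{prop:lower}
Fix $a,b\geq1$ and $\lambda\in\{-2,0\}$ with $M_\lambda(a,b)<1$. Then for large $k$ every eigenvalue of $V_{a,b}$ is greater than $\lambda$.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are smooth non-zero $u\in V_{a,b}$ with $Q_\lambda(u)\leq0$. Put $f_j=u_j/J_j$ for $j=1,2$, and
\[
E=\sum_{j=1}^2\int_TJ_j^2\bigl(|\nabla f_j|^2-\lambda|f_j|^2\bigr)+\int_TJ^2|\nabla(u_3/J)|^2\geq0 .
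\]
Since $\lambda\leq0$, Lemma~\ref{lem:pos}(iii) gives $0\geq Q_\lambda(u)\geq E+Q(u_0)$. We apply the reverse Cauchy--Schwarz inequality \eqref{reverse} to $u_0$ and $K$. By \eqref{green} and \eqref{QK},
\begin{equation}\label{seam}
E\leq\frac{1+o(1)}\eps\,\Bigl|\int_\ell u_0\,d\omega\Bigr|^2 .
\end{equation}

Let $\bar f_1,\bar f_2$ be the collar averages. We normalize $u$ by
\begin{equation}\label{normalization}
\frac E\eps+\bigl|\bar f_1(\tau/2)\bigr|^2+\bigl|\bar f_2(\tau/2+\pi/4)\bigr|^2=1 .
\end{equation}
This is possible. Indeed, if the left-hand side vanished, then $u_1=u_2=u_3=0$. By \eqref{matching} we would have $u\in H^1_0(D)$, contradicting Lemma~\ref{lem:pos}(i).

Lemma~\ref{lem:trace} and its counterpart now provide limits $F_1$ on $(0,\tau]$ and $F_2$ on $[\tau,\pi/2)$. Solving \eqref{matching} gives, on $\ell$,
\begin{align*}
u_0/\eps&=\ii\bigl(a\sigma+o(1)\bigr)u_1+\ii\bigl(b\kappa+o(1)\bigr)u_2,\\
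u_3/\eps&=\ii\bigl(b\kappa+o(1)\bigr)u_1+\ii\bigl(a\sigma+o(1)\bigr)u_2,
\end{align*}
where the coefficients do not depend on $t$. The first relation, Lemma~\ref{lem:trace}(i) and \eqref{seam} yield
\begin{equation}\label{limsup}
\limsup E/\eps\leq\sigma^2\kappa^2\,|aF_1(\tau)+bF_2(\tau)|^2 .
\end{equation}

By the second relation and Lemma~\ref{lem:trace}(ii), $u_3|_\ell/\eps\to\ii b\kappa F_1\cos t$ in $L^2_\loc(0,\tau)$. On $T_1(\delta)$ we have $J\to\cos t$ uniformly, and $u_3$ vanishes for $\varphi=0$. Let $I\subset(0,\tau)$ be a compact interval. The Cauchy--Schwarz inequality in $\varphi$ gives
\[
\frac1\eps\int_{T\cap\{t\in I\}}J^2|\nabla(u_3/J)|^2\geq(1-o(1))\int_I\frac{|u_3|_\ell|^2}{\eps\beta\sin t}\,dt\longrightarrow\kappa\int_I\frac{b^2\cos^2t}{\sin t}\,|F_1|^2\,dt .
\]
The counterpart holds on the second wing, which is disjoint from the first. Adding these two bounds to Lemma~\ref{lem:trace}(iii) and its counterpart, we obtain
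\begin{equation}\label{liminf}
\liminf E/\eps\geq\E_1(F_1)+\E_2(F_2)\geq\kappa^2N_1|F_1(\tau)|^2+\sigma^2N_2|F_2(\tau)|^2 .
\end{equation}

Since $M_\lambda(a,b)<1$, Lemma~\ref{lem:model} shows that \eqref{limsup} and \eqref{liminf} force $F_1(\tau)=F_2(\tau)=0$. Then $E/\eps\to0$ and $\E_1(F_1)=\E_2(F_2)=0$. Hence $F_1=F_2=0$, which contradicts \eqref{normalization}.
\end{proof}

\subsection{Proofs of Theorem~\ref{main} and its corollaries}

For $\rho\geq1$ and $h=\sqrt{1+\rho^2}$, let $a_0(\rho)$ and $a_1(\rho)$ be the positive roots of
\[
a_0^2+a_0h=\rho^2,\qquad a_1^2+a_1\rho^2/h=1+\rho h .
\]
By \eqref{windows}, $\rho\in I_a$ if and only if $a_0(\rho)<a<a_1(\rho)$.

\begin{lemma}[The intervals $I_a$]\label{lem:windows}
The functions $a_0<a_1$ increase strictly to infinity. For $a\geq2$, the set $I_a$ is the non-empty interval $(\rho_a^-,\rho_a^+)$ determined by $a_1(\rho_a^-)=a=a_0(\rho_a^+)$. These intervals have disjoint closures, and only finitely many of them meet any bounded set.
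\end{lemma}

\begin{proof}
Since $\rho<h<2\rho$, both roots are less than $h$. For $0<a<h$ we have
\[
\partial_\rho(\rho^2-ah)=\rho\Bigl(2-\frac ah\Bigr)>0,\qquad
\partial_\rho\Bigl(\rho h-\frac{a\rho^2}h\Bigr)>h+\frac{\rho^2}h-\rho-\frac\rho{h^2}>0 .
\]
So both roots increase strictly, and $a_0$ is clearly unbounded. Subtracting the defining equations gives
\[
(a_1-a_0)\Bigl(a_1+a_0+\frac{\rho^2}h\Bigr)=1+\rho(h-\rho)+\frac{a_0}h\in\Bigl(0,\frac52\Bigr).
\]
Thus $a_0<a_1$ always. When $a_1\geq2$, the second factor exceeds $2+1/\sqrt2$, so $a_1-a_0<1$. Since $a_1(1)<2$, all claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By compactness, it suffices to prove the conclusion for all large terms of a sequence with $k\to\infty$ and $m/k\to\rho\in X$. For such terms, $m/k\in I_a$ if and only if $\rho\in I_a$.

By Proposition~\ref{prop:MR}(ii), a space $V_{a,b}$ that has an eigenvalue below $-2$ has no eigenvalue in $[-2,0]$. By Proposition~\ref{prop:upper}(ii), only the finitely many pairs with $a+b<n_0$ remain to be examined. For large $k$, their sign variants define distinct characters. Put $x=\sigma a$ and $y=\kappa b$.

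\emph{Pairs with $a,b\leq1$.} By Proposition~\ref{prop:MR}, these contribute the eigenvalue $-2$ with multiplicity $4$, the eigenvalue $0$ with multiplicity $2+4$, and nothing in between. All ten eigenfunctions come from conformal vector fields.

\emph{Pairs with $b\geq2$, or with $b=0$ and $a\geq2$.} We have $M_{-2}(a,0)=a^2$ and $M_{-2}(0,b)=b^2$. If $a\geq1$ and $b\geq2$, then $x+y\geq\sigma+2\kappa\geq2$, because $\kappa\geq\sigma$. So
\[
M_{-2}(a,b)=\frac{x^2}{y+\sigma^2}+\frac{y^2}{x+\kappa^2}\geq\frac{(x+y)^2}{x+y+1}\geq\frac43 .
\]
By Proposition~\ref{prop:upper}(i), none of these pairs contributes an eigenvalue in $[-2,0]$.

\emph{Pairs with $b=1$ and $a\geq2$.} A direct computation gives
\[
M_{-2}(a,1)-1=\frac{x\,(x^2+\kappa^2x-\kappa-\sigma^2)}{(\kappa+\sigma^2)(x+\kappa^2)},\qquad
M_0(a,1)-1=\frac{(x^2-\sigma^2)(x^2+x-\kappa^2)}{x(1+x)} .
\]
Since $\sigma=1/h$ and $\kappa=\rho/h$, these expressions have the signs of $a-a_1(\rho)$ and $a-a_0(\rho)$ respectively. Neither vanishes, because $\rho\in X$. Propositions~\ref{prop:upper}(i) and~\ref{prop:lower} show that, for large $k$, the lowest eigenvalue of $V_{a,1}$ is
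\begin{itemize}[itemsep=0pt]
\item less than $-2$ if $a>a_1(\rho)$,
\item in $(-2,0)$ if $a_0(\rho)<a<a_1(\rho)$, that is, if $\rho\in I_a$,
\item positive if $a<a_0(\rho)$.
\end{itemize}
By Lemma~\ref{lem:windows}, the second case occurs for at most one $a$. In that case each of the four spaces $V_{\pm a,\pm1}$ contributes exactly one eigenvalue in $(-2,0)$ and no Jacobi field, by Proposition~\ref{prop:MR}(ii). In view of \eqref{weiner}, this proves the formulas for $\ind_\W$ and $\nul_\W$.

Suppose finally that $\ind_\W(\Sigma)=0$. The argument for local minimality is standard. The tangent space to the M\"obius orbit of $\Sigma$ is the ten-dimensional kernel of $\W''$. By the inverse function theorem, any surface $C^2$-close to $\Sigma$ has a M\"obius image that is the normal graph of a $C^2$-small function $u$ orthogonal to this kernel in $L^2$. By \eqref{weiner} and elliptic regularity, $\W''(u)\geq c\|u\|_{H^2}^2$. The Willmore integrand is a smooth function of $(u,\nabla u,\nabla^2u)$, so the energy of the graph equals
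\[
\W(\Sigma)+\tfrac12\W''(u)+O\bigl(\|u\|_{C^2}\|u\|_{H^2}^2\bigr).
\]
This exceeds $\W(\Sigma)$ unless $u=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
For $\rho=11/4$ we have $h=\sqrt{137}/4$ and $4+2\rho^2/h>9.1>1+\rho h$. So $11/4<\rho_2^-$, and Theorem~\ref{main} applies with $X=[1,11/4]$. By Lemma~\ref{lem:wings}(i),
\[
\W(\xi_{m-1,k-1})=8mk\,|T|\geq4\pi\bigl(m+k-\sqrt{m^2+k^2}\bigr)\geq4\pi(2-\sqrt2)\,k .
\]
Given $n$, take $r$ large and set $R=r(r+1)\cdots(r+n)$. For $j=1,\dots,n$ define
\[
m_j-1=\frac{R(r+j)}r,\qquad k_j-1=\frac{Rr}{r+j}.
\]
The corresponding surfaces all have genus $R^2$. They are strict local minimizers for large $r$, since $m_j/k_j\to1$ and $k_j\to\infty$ as $r\to\infty$. Their numbers of umbilics, $2m_j+2k_j$, are distinct. As this number is a M\"obius invariant, the surfaces are pairwise inequivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unstable}]
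We have $3\in I_2$, because $9<4+2\sqrt{10}$ and $4+18/\sqrt{10}<1+3\sqrt{10}$. So the first claim is Theorem~\ref{main} with $X=\{3\}$.

Over the pairs $3\leq k\leq m\leq n$, the ratio $k/m$ becomes uniformly distributed in $(0,1)$ as $n\to\infty$. The proportion of pairs with $k<k_0$ tends to zero for any fixed $k_0$. It remains to apply Theorem~\ref{main} to compact sets $X$ which are finite unions of intervals, and whose images under $\rho\mapsto1/\rho$ have measure arbitrarily close to $1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BauerKuwert} M. Bauer and E. Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), 553--576.
\bibitem{CSW} A. Carlotto, M. B. Schulz and D. Wiygul, \emph{Spectral estimates for free boundary minimal surfaces via Montiel--Ros partitioning methods}, arXiv:2301.03055.
\bibitem{ChoeSoret} J. Choe and M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $\Sp^3$}, Indiana Univ. Math. J. 58 (2009), 269--281.
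\bibitem{HKS} L. Hsu, R. Kusner and J. Sullivan, \emph{Minimizing the squared mean curvature integral for surfaces in space forms}, Experiment. Math. 1 (1992), 191--207.
\bibitem{KW20} N. Kapouleas and D. Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. 8 (2020); arXiv:1904.05812.
\bibitem{KW22} N. Kapouleas and D. Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, J. Reine Angew. Math. 786 (2022); arXiv:2010.09371.
\bibitem{KarpukhinSchulz} M. Karpukhin and M. B. Schulz, \emph{Index and nullity of minimal surfaces via representation theory}, arXiv:2610.03023.
\bibitem{Kusner} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.
\bibitem{KusnerWang} R. Kusner and P. Wang, \emph{Willmore stability of minimal surfaces in the $n$-sphere}, arXiv:2611.26238.
\bibitem{Lawson} H. B. Lawson, Jr., \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.
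\bibitem{MarquesNeves} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014), 683--782.
\bibitem{MontielRos} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991, 147--174.
\bibitem{Schoen} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 111--126.
\bibitem{Simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.
\bibitem{Weiner} J. L. Weiner, \emph{On a problem of Chen, Willmore, et al.}, Indiana Univ. Math. J. 27 (1978), 19--35.
\bibitem{Wiygul} D. Wiygul, \emph{Morse index of Karcher saddle towers in $\mathbb R^2\times\Sp^1(m)$}, arXiv:2608.13451.
\end{thebibliography}

\end{document}
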